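# Learning Mixtures of Dense Ising Models at Any Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** An Ising model of bounded $\ell_1$-width can be learned by regressing each spin on the others, whatever its graph and temperature. We ask what survives when the samples come, unlabeled, from a mixture of $k$ such models. Existing methods for mixtures of graphical models condition on the neighbors of a node, and therefore need sparse graphs. We show that for fixed $k$ and fixed width, every such mixture on $p$ nodes can be learned to total variation distance $\varepsilon$ from $\mathrm{poly}(p/\varepsilon)$ samples, in time $(p/\varepsilon)^{O(\log(p/\varepsilon)/\log\log(p/\varepsilon))}$. Nothing is assumed about degrees, mixing weights, separation or correlation decay, and the output is itself a mixture of at most $k$ Ising models. The time becomes polynomial when a suitable entrywise bound on the couplings is known, as it is for mean-field models and long-range lattice models.

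## 1 Introduction

The Ising model describes $p$ binary variables that interact in pairs. When data are pooled from several populations, or are influenced by a hidden variable, the natural model is a *mixture* of Ising models, each with its own interaction graph. The learning problem is to recover such a mixture from unlabeled samples. Polynomially many samples suffice if computation is unlimited (Ashtiani et al., 2018; Devroye et al., 2020), so the difficulty is computational.

For a single model, Ravikumar, Wainwright and Lafferty (2008) showed how to avoid the intractable partition function. The conditional law of one spin is logistic in the others, so each neighborhood can be estimated by $\ell_1$-regularized logistic regression. Later work removed their incoherence condition (Bresler, 2015; Vuffray et al., 2016) and then the bound on the degree (Klivans and Meka, 2017; Wu et al., 2019). The only assumption now needed is bounded *width*, meaning that the parameters at each node have bounded $\ell_1$-norm.

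Much less is known for mixtures. When the graphs are empty, Feldman et al. (2008) and Chen and Moitra (2019) give polynomial-time algorithms for every fixed $k$. Anandkumar et al. (2012) allow edges, provided that the union of the graphs has small separators, certain matrices have full rank, and one variable is isolated. Gordon et al. (2023) treat non-degenerate mixtures of Bayesian networks on a known graph of bounded degree, and Mazaheri et al. (2026) identify that graph for generic parameters. Mixtures of exponential families are also the subject of a recent preprint of Sood and Shah (2026), with which we have not made a detailed comparison. The three graph-based methods make a few variables independent by conditioning on their neighbors, at a cost exponential in the number of neighbors. For general mixtures of bounded width, we know of no earlier subexponential algorithm, even when $k=2$.

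The main contribution of this paper is an algorithm for all such mixtures, with polynomial sample complexity and quasi-polynomial running time. It runs in polynomial time for mean-field and long-range lattice models, whose graphs may be complete. We do not obtain polynomial time for the entire class.

Local conditional prediction is used three times. First, we regress a small block of spins on the remaining spins. Second, we apply node-wise logistic regression to each isolated component. Third, we choose among candidate mixtures by the pseudo-likelihood of Besag (1975). The last step needs a new argument, because local conditionals can be blind to the relative weights of distant modes (compare Koehler et al., 2023).

Several tools come from elsewhere. The block regression uses multicalibration (Hébert-Johnson et al., 2018), a notion related to that used by Gollakota et al. (2023) for single-index models. Low-degree approximation of functions of $\ell_1$-bounded forms appears in Goel et al. (2020). Searching for a gap between scales follows Feldman et al. (2008) and Moitra and Valiant (2010). Removing components by difference operators is a discrete version of a device used by Liu and Moitra (2021).

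Section 2 gives background, and Section 3 states the main result. Section 4 treats separated mixtures, Section 5 removes the separation assumption, and Section 6 analyzes the final selection step. Section 7 concludes.

**Notation.** Let $V=\{1,\dots,p\}$ with $p\ge3$. For $T\subseteq V$, $x_T$ is a subvector and $\chi_T(x)=\prod_{l\in T}x_l$. We write $x^r$ for $x$ with spin $r$ flipped. For measures, $\|\cdot\|_1$ is the $\ell_1$-norm. The letters $C,c$ denote positive constants that depend only on $k$ and the width $\lambda$, and may change from line to line. Accuracy parameters are reciprocals of integers, and real arithmetic has unit cost.

## 2 Background and problem formulation

### 2.1 Ising models and their mixtures

An Ising model with *fields* $\theta_r$ and *couplings* $\theta_{rl}=\theta_{lr}$ is the distribution on $\{-1,1\}^V$ given by
$$P_\theta(x)=\frac{e^{H_\theta(x)}}{Z_\theta},\qquad H_\theta(x)=\sum_r\theta_rx_r+\sum_{r<l}\theta_{rl}x_rx_l .$$
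Its width is $\max_r(|\theta_r|+\sum_l|\theta_{rl}|)$. We observe $n$ independent samples from
$$P=\sum_{a=1}^kw_aP_a,\qquad P_a=P_{\theta^a}.$$
The parameters need not be identifiable, so our goal is to output a mixture close to $P$ in total variation.

A *pinning* $(S,z)$ is an assignment $x_S=z$. The conditional law $P_\theta(\cdot\mid z)$ is an Ising model on $V\setminus S$, with the same couplings and no larger width.

### 2.2 Neighborhood-based logistic regression

Under $P_\theta$, the conditional mean of $X_r$ given the other spins is $\tanh(\theta_r+\sum_l\theta_{rl}x_l)$. If the width is at most $\lambda+1$, each value of $X_r$ has conditional probability at least $\gamma=1/(1+e^{2\lambda+2})$. Hence any assignment to $j$ spins has probability at least $\gamma^j$, given any other spins. By averaging, this also holds for mixtures.

With $\tilde X=(1,X_{\setminus r})$, the regression problem at node $r$ is
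$$\min_{\|\phi\|_1\le\lambda+1}\ \mathbb E_{\theta}\big[\log 2\cosh(\phi\cdot\tilde X)-X_r\,\phi\cdot\tilde X\big].\tag{1}$$
We will not have samples from the individual components. Instead we use a *$\kappa$-oracle* for a distribution, which returns the expectation of any function bounded by $1$ to within $\kappa$.

### 2.3 Block conditionals

For a block $B\subseteq V$, the law of $X_B$ given $X_{\setminus B}=x$ under $P_a$ is proportional to
$$f_a(y;x)=\exp\Big\{\sum_{j\in B}\Big(\theta^a_j+\sum_{l\notin B}\theta^a_{jl}x_l\Big)y_j+\sum_{j<j'\in B}\theta^a_{jj'}y_jy_{j'}\Big\}.\tag{2}$$
We write $\Psi_a(y\mid x)$ for the normalized law. Our blocks have constant size, so this normalization is easy to compute.

## 3 Method and theoretical guarantees

### 3.1 Assumptions

**[A1] Bounded width.** Every $\theta^a$ has width at most $\lambda$.

The second assumption is optional and affects only the running time.

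**[A2] Known envelope.** We are given numbers $q_{rl}$ with $|\theta^a_{rl}|\le q_{rl}$ for all $a,r,l$, and $\max_r\sum_lq_{rl}\le\lambda\log p$.

### 3.2 Statement of main result

**Theorem 1.** *For every $k\ge1$ and $\lambda\ge1$ there are a constant $C$ and an algorithm with the following property. Let $\varepsilon,\delta\in(0,1/2)$ and $L=\log(p/\varepsilon)$, and let $P$ satisfy A1. Given $n=\lceil(p/\varepsilon)^C\log(1/\delta)\rceil$ samples, the algorithm outputs a mixture $\widehat P$ of at most $k$ Ising models of width at most $\lambda$ such that*
$$\mathbb P\big[\|\widehat P-P\|_1\le\varepsilon\big]\ge1-\delta .$$
*Its running time is at most $n^Cp^{CL/\log L}$. If A2 also holds, its running time is at most $n^C$.*

**Remarks.** The constant $\lambda$ is arbitrary, so the components may be at low temperature and have many modes. They may also be arbitrarily close to one another.

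Assumption A2 covers mean-field models, with $q_{rl}=\lambda/p$. It also covers lattice models whose couplings decay at least as fast as the distance to the power minus the dimension. Both classes have $\binom p2$ unknown couplings per component.

An Ising model with $h$ hidden spins has an observed marginal that is a mixture of $2^h$ Ising models. Theorem 1 therefore applies for fixed $h$ when the observed nodes have bounded width, with no condition on the hidden nodes.

The constant $C$ is large, and our proof does not give it explicitly.

### 3.3 Calibration in place of conditioning

Suppose that we knew the laws $\Psi_a(\cdot\mid x)$ on a small block $A$, and that they were linearly independent. A signed weight depending on $X_A$ could then cancel all components but one, and problem (1) would recover that one. In a dense model, however, these laws depend on order $p$ unknown couplings, which are too many to guess.

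We therefore train a predictor of the block from the remaining spins, until its residual is uncorrelated with a dictionary of monomials on each level set of the predictor. The $\ell_1$-bound places the functions (2) near the span of the dictionary. It follows that typical predictions lie near the span of the true block laws, and the couplings can be read from them by solving a problem of constant size.

This argument needs the components to differ in many places.

**Definition 1.** Let $M=M(k)$ be the constant fixed in Appendix A.1. A family of at most $2k$ Ising models is *$\sigma$-separated* if each pair $\theta,\theta'$ satisfies one of the following:

1. $|\theta_{jl}-\theta'_{jl}|\ge\sigma$ for $M$ disjoint pairs $\{j,l\}$;
2. the couplings are identical, and $|\theta_j-\theta'_j|\ge\sigma$ for $M$ nodes $j$.

The *pattern* of the family records which alternative holds for each pair, together with $M$ witnesses. The nodes in the witnesses form the *anchor set* $A$, with $|A|\le4k^2M$. Models with identical couplings form a *class*. Conditioning on spins outside $A$ preserves the separation and the pattern.

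Section 5 shows that after a constant number of spins are pinned, every mixture is extremely close to a separated one.

## 4 Analysis under separation

**Proposition 1.** *There is a constant $D$ such that the following holds for $\sigma\le c/p$. Let $P$ be a mixture of $m\le k$ models on at most $p$ nodes. Suppose that they are $\sigma$-separated, have width at most $\lambda+1$, and have weights at least $\sigma^2$. Using $\sigma^{-C}$ rounds of queries to a $\sigma^D$-oracle for $P$, one can compute a list of $\sigma^{-C}$ parameter vectors that contains each component to entrywise error $\sigma$. The time is $\sigma^{-C}$ times the size of the dictionaries in Lemma 3, taken with $\alpha\ge\sigma^C$.*

### 4.1 Key technical results

The four lemmas below are proved in Appendix A. In the first two, all parameters are at most $\lambda+2$ in absolute value, $\sigma\le1/2$, and $|B|\le4k^2M+1$.

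**Lemma 1 (Independence).** *Let $\theta^1,\dots,\theta^m$, with $m\le2k$, be $\sigma$-separated models on $B$. If $F$ is the matrix with columns $e^{H_{\theta^a}}$, then $\det(F^\top F)\ge\sigma^C$. Consequently, the least singular value of $F$ is at least $\sigma^C$, and this remains true when the columns are normalized to sum to one.*

**Lemma 2 (Stability).** *Let $B=A\cup\{r\}$ with $r\notin A$. Let $(\theta^a)_{a\le m}$ and $(\tilde\theta^a)_{a\le m}$, with $m\le k$, be $\sigma$-separated families on $B$ with the same pattern and anchor set $A$. For $\beta,\tilde\beta\in[-1,1]^m$, put*
$$\Delta=\Big\|\sum_a\beta_ae^{H_{\theta^a}}-\sum_a\tilde\beta_ae^{H_{\tilde\theta^a}}\Big\|_2+\max_{a;\ j,j'\in A}|\theta^a_{jj'}-\tilde\theta^a_{jj'}| .$$
*Then $\sigma\,|\tilde\beta_a|\,|\theta^a_{jr}-\tilde\theta^a_{jr}|\le C\Delta^{1/C}$ for all $a$ and all $j\in A$.*

For a block $B$ of the same size in the mixture of Proposition 1, let $\Omega_B$ be the set of vectors
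$$\omega=\sum_a\sum_{j\in B}n_{aj}\,(\theta^a_{jl})_{l\notin B},\qquad n_{aj}\in\mathbb Z,\quad|n_{aj}|\le2k .$$
A product of at most $2k$ functions of the form (2) is a bounded multiple of $e^{\omega\cdot x}$ for some $\omega\in\Omega_B$.

**Lemma 3 (Dictionary).** *For $\alpha\le c$, one can construct, without knowing the parameters, a family $\mathcal T$ of subsets of $V\setminus B$ with the following property. For each $\omega\in\Omega_B$, the function $e^{\omega\cdot x}$ is uniformly within $\alpha$ of some $\sum_{T\in\mathcal T}c_T\chi_T(x)$ with $\sum_T|c_T|\le p^C$. In general,*
$$|\mathcal T|\le p^{C\log(1/\alpha)/\log\log(1/\alpha)} .$$
*Under A2, a random family of size $p^C\alpha^{-2}\log(1/\delta')$ works with probability at least $1-\delta'$.*

**Lemma 4 (Regression).** *Given a $\kappa$-oracle for an Ising model of width at most $\lambda+1$, with $\kappa\le1$, projected gradient descent on (1) recovers every parameter to within $Cp\sqrt\kappa$ in $O(p/\kappa^2)$ rounds.*

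### 4.2 Proof of Proposition 1

Let $\alpha=\sigma^{D_1}$, where $D_1$ is a large constant fixed at the end. The constants in the error bounds below do not depend on $D_1$. Put $N=(1+1/\alpha)^{2^{4k^2M+1}}$, and choose $D$ so that $\sigma^D\le\alpha^2/N$. Since $\sigma\le c/p$, constants and powers of $p$ can be absorbed into $\sigma^{-C}$.

We guess $m$, the pattern, and the fields and couplings of all components inside $A$, rounded down to multiples of $\alpha$. There are $\alpha^{-C}$ guesses. We analyze the correct one. The others are stopped after the same amount of time, and each contributes at most $k$ vectors to the list.

**Calibrated regression.** Fix $r\notin A$ and let $B=A\cup\{r\}$. Write $Y=X_B$ and $X'=X_{\setminus B}$, and let $e_Y$ be the indicator vector of $Y$. A *predictor* is a function $v(X')$ whose coordinates are indexed by $y\in\{-1,1\}^B$ and are multiples of $\alpha$ in $[0,1]$. It has at most $N$ values $u$, and their preimages are called *cells*. Define
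$$\mathrm{viol}(u)=\max_{T\in\mathcal T,\,y}\Big|\mathbb E\big[1\{v(X')=u\}\,\chi_T(X')\,(1\{Y=y\}-u_y)\big]\Big| .$$

Start from $v=0$. While the oracle's estimate of $\sum_u\mathrm{viol}(u)$ exceeds $3\alpha/2$, update every cell as follows. Take the maximizing pair $(T,y)$, add $\pm\alpha\chi_T$ to coordinate $y$ with the estimated sign, and clip to $[0,1]$.

The true signed correlations of the chosen tests sum to at least $\alpha$. Hence each update lowers $\mathbb E\|e_Y-v\|_2^2$ by at least $2\alpha^2-\alpha^2$. After at most $\alpha^{-2}$ updates, we have a predictor with $\sum_u\mathrm{viol}(u)\le2\alpha$.

Call a cell *admissible* if its estimated mass is at least $2\alpha/N$ and its estimated violation is at most $\sqrt\alpha$ times that estimate. The inadmissible cells have total mass at most $C\sqrt\alpha$. On an admissible cell, the true violation is at most $3\sqrt\alpha$ times the true mass. By Lemma 3,
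$$\big|\mathbb E[\langle\varphi(X'),u-e_Y\rangle\mid v(X')=u]\big|\le\sigma^{-C}\sqrt\alpha\tag{3}$$
whenever each coordinate of $\varphi$ is a linear combination, with bounded coefficients, of the functions $e^{\omega\cdot x}$, $\omega\in\Omega_B$.

**Predictions lie near the true span.** Let $F(x)$ have columns $f_a(\cdot\,;x)$, and let $G=F^\top F$. By Lemma 1, $\sigma^C\le\det G\le C$. Decompose $u$ orthogonally as
$$u=F(x)\beta(x,u)+\rho(x,u),\qquad\beta=G^{-1}F^\top u .$$
The vector
$$(\det G)\rho=(\det G)u-F\,\mathrm{adj}(G)F^\top u$$
is a polynomial of degree $2m$ in the entries of $F$, so it is a valid test in (3). It is orthogonal to $\mathbb E[e_Y\mid X']$, which lies in the column space of $F$. Its inner product with $u$ is $\det G\,\|\rho\|_2^2$. Therefore, on every admissible cell,
$$\mathbb E\big[\|\rho(X',u)\|_2^2\mid v(X')=u\big]\le\sigma^{-C}\sqrt\alpha .\tag{4}$$

Next apply (3) to row $a$ of $\mathrm{adj}(G)F^\top$. Its inner product with $u$ is $(\det G)\beta_a$. Its inner product with $\mathbb E[e_Y\mid X']$ is
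$$\det G\cdot\frac{\mathbb P[\text{component }a\mid X']}{\sum_yf_a(y;X')},$$
whose expectation is at least $\sigma^C$. Both inner products are bounded by $C$.

By (4), outside an event of probability $\sigma^{-C}\alpha^{1/4}$, the cell is admissible and $\|\rho\|_2\le\alpha^{1/8}$. For large $D_1$, there is thus a constant $C_1$ for which the following hold.

- **(a)** Always $\|\beta(x,u)\|_\infty\le\sigma^{-C_1}$.
- **(b)** Every admissible cell $u$ contains a point $x$ with $\|\rho(x,u)\|_2\le\alpha^{1/8}$.
- **(c)** For each $a$, some pair $(x,u)$ as in (b) has $|\beta_a(x,u)|\ge\sigma^{C_1}$.

**Recovering the anchor couplings.** A *fit* to $u$ consists of coefficients $\tilde\beta$ and a $\sigma/2$-separated family $(\tilde\theta^b)$ on $B$. The family must have the guessed pattern, the guessed couplings inside $A$, and parameters bounded by $\lambda+2$. We also require
$$\|\tilde\beta\|_\infty\le2\sigma^{-C_1},\qquad\Big\|u-\sum_b\tilde\beta_be^{H_{\tilde\theta^b}}\Big\|_2\le2\alpha^{1/8}.$$

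For each $a$, search the admissible cells and a grid of mesh $\alpha$ for a fit with $|\tilde\beta_a|\ge\sigma^{C_1}/2$. The grid has constant dimension. Such a fit exists, since we can round the true representation in (c).

Compare any fit that is found with the true representation of the same $u$ given by (b). Divide both coefficient vectors by $2\sigma^{-C_1}$ and apply Lemma 2. This gives
$$|\tilde\theta^a_{jr}-\theta^a_{jr}|\le\sigma^{-C}\alpha^{1/C}\qquad(j\in A).$$
Repeating for every $r\notin A$, we learn all parameters that meet $A$. We can therefore evaluate each block law $\Psi_a(\cdot\mid x)$ on $A$, at every $x$, with error $\sigma^{-C}\alpha^{1/C}$.

**Isolating a component.** Let $g_a(\cdot\,;x)$ be row $a$ of the pseudo-inverse of the matrix with columns $\Psi_b(\cdot\mid x)$. By Lemma 1,
$$|g_a|\le\sigma^{-C},\qquad\sum_yg_a(y;x)\Psi_b(y\mid x)=1\{a=b\}.\tag{5}$$
The same singular value bound shows that we can evaluate $g_a$ with error $\sigma^{-C}\alpha^{1/C}$. For any function $\psi$ on the full cube, (5) gives
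$$\mathbb E_P\Big[g_a(X_A;X_{\setminus A})\sum_y\Psi_a(y\mid X_{\setminus A})\,\psi(y,X_{\setminus A})\Big]=w_a\,\mathbb E_{P_a}[\psi].$$
Taking $\psi=1$ estimates $w_a\ge\sigma^2$. Dividing by this estimate yields a $\kappa$-oracle for $P_a$, with $\kappa=\sigma^{-C}\alpha^{1/C}$. Lemma 4 then recovers $\theta^a$ to within $Cp\sqrt\kappa$, which is at most $\sigma$ for large $D_1$. ∎

## 5 Removing the separation assumption

### 5.1 Separation by pinning

**Lemma 5.** *Let $P_1,\dots,P_K$, with $K\le2k$, have width at most $\lambda$, and let $w_a\in[0,1]$. Fix an integer $D\ge1$, a number $\eta\le c/p$, and a pinning $(S_0,z_0)$. Then there exist*

- *an extension $(S,z)$ of the pinning with $|S\setminus S_0|\le12kM$,*
- *a scale $\sigma\in\{\eta^{(D+4)^i}:0\le i\le6k\}$, and*
- *a $\sigma$-separated family of representatives on $V\setminus S$, each of width at most $\lambda+1$ and with the couplings of some $P_a$,*

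*with the following properties. Each $a$ either has $w_a\le\sigma^D$, or is assigned a representative $\bar a$ with*
$$\big|\log\big(P_a(\cdot\mid z)/P_{\bar a}\big)\big|\le\sigma^D .$$
*Each representative is assigned to some $a$ with $w_a\ge\sigma$.*

*Proof.* Initially each conditional model represents itself. At stage $i=1,2,\dots$, use the threshold $\sigma_i=\eta^{(D+4)^{6k+1-i}}$ and make one of the following moves, if any is available.

1. If a remaining index has $w_a<\sigma_i$, discard it, and delete any representative left unassigned.
2. Suppose that two representatives have different couplings but violate alternative 1 of Definition 1 at scale $\sigma_i$. Take a maximal matching of pairs on which their couplings differ by at least $\sigma_i$, and pin its endpoints to $+1$. Then give the whole class of the second representative the couplings of the first.
3. Suppose that two representatives have identical couplings but violate alternative 2 at scale $\sigma_i$. Pin to $+1$ the nodes where their fields differ by at least $\sigma_i$. Then replace the second representative by the first.

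Each move lowers the total number of remaining indices, representatives and classes, which starts at no more than $6k$. So the process stops at a stage $i\le6k+1$, and we set $\sigma=\sigma_i$. The family is then $\sigma$-separated, and each move has pinned at most $2M$ nodes.

A move at stage $j<i$ changes each parameter on the unpinned nodes by less than $\sigma_j\le\sigma^{D+4}$. In total, widths grow by at most $6kp\sigma^{D+4}\le1$, and log-probabilities change by at most $12kp^2\sigma^{D+4}\le\sigma^D$. Discarded weights are below $\sigma^{D+4}$. ∎

### 5.2 A list containing all components

**Proposition 2.** *Let $P$ satisfy A1 and let $\eta\le c/p$. From $\eta^{-C}\log(1/\delta)$ samples, one can compute a list $\mathcal L$ of $\eta^{-C}$ models of width at most $\lambda$. With probability at least $1-\delta$, the list contains each component with $w_a\ge\eta$ to entrywise error $C\eta$. The time is polynomial in the sample size, multiplied by the size of a dictionary with $\alpha\ge\eta^C$.*

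*Proof.* Apply Lemma 5 with exponent $D+1$, where $D$ comes from Proposition 1. A pinning of constant size has probability at least $\gamma^{|S|}$ under each component. Hence $P(\cdot\mid z)$ is within $C\sigma^{D+1}\le\sigma^D/2$ in $\ell_1$ of a mixture satisfying the hypotheses of Proposition 1. That mixture inherits A2 from $P$.

Empirical conditional means, computed on a fresh batch in each round, supply the required oracle. By Hoeffding's inequality, the batch size depends only logarithmically on the number of queries. Run Proposition 1 for all pinnings of size at most $24kM$ and all possible scales, with $\delta'=\delta\eta^C$ in Lemma 3. A union bound gives the stated sample size.

Fix a component $\theta$ of weight at least $\eta$. It is never discarded. Starting from the empty pinning, Lemma 5 gives a pinning $(S,z)$ whose list contains the parameters of $P_\theta(\cdot\mid z)$ to within $2\eta$. Here we use that parameters are Fourier coefficients of the log-density. We thus obtain the couplings outside $S$ and the conditional fields
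$$\theta_l+\sum_{j\in S}\theta_{lj}z_j\qquad(l\notin S).\tag{6}$$

For each $j\in S$, apply Lemma 5 again, starting from $(S,z^j)$. Call the extension $(S_j,z')$. Its list contains the conditional field at each $l\notin S_j$, and this field exceeds (6) by
$$-2z_j\theta_{lj}+\sum_{i\in S_j\setminus S}\theta_{li}z'_i .$$
The sum is already known, so $\theta_{lj}$ is determined to within $C\eta$.

Only constantly many parameters $\theta_j$ and $\theta_{jl}$, with $j\in S$ and $l\in S_j$, remain. Guess them on a grid of mesh $\eta$. Then (6) determines the other fields.

Enumerating the pinnings, list elements and grid values produces $\eta^{-C}$ vectors, one of which is within $C_2\eta$ of $\theta$. Soft-threshold every entry at $C_2\eta$, and discard vectors of width greater than $\lambda$. The accurate vector is now entrywise no larger than $\theta$ in absolute value, so it survives. ∎

## 6 Selection by pseudo-likelihood

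Standard hypothesis selection requires sampling from the candidates or evaluating their probabilities. Neither is available at low temperature, so we use conditional laws again.

A *candidate* is a distribution $Q(x)\propto\sum_be^{t_b+H_b(x)}$ built from at most $k$ models $P_b$ of width at most $\lambda$. Its single-site conditionals are easy to compute, as are its posteriors
$$\pi_b(x)=\frac{e^{t_b+H_b(x)}}{\sum_{b'}e^{t_{b'}+H_{b'}(x)}} .$$
Let $\mu_r^P$ and $\mu_r^Q$ denote the conditional means of $X_r$ given the other spins.

### 6.1 Conditional laws determine the mixture

**Proposition 3.** *There is a constant $C_3$ such that the following holds for $\varepsilon'\le c/p$. If $P$ satisfies A1 and a candidate $Q$ satisfies*
$$\kappa:=\max_r\mathbb E_P|\mu_r^P-\mu_r^Q|\le(\varepsilon')^{C_3},$$
*then $\|P\pi_b-\mathbb E_P[\pi_b]\,P_b\|_1\le\varepsilon'$ for every $b$.*

For a nonnegative measure $\nu$ and a model $P_\theta$, define the *defect* at $r$ to be
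$$\sum_x\big|\nu(x)-\nu(x_{\setminus r})P_\theta(x_r\mid x_{\setminus r})\big| .$$
Let $\mathrm{osc}_Uh(x)$ be the maximum minus the minimum of $h$ over configurations that agree with $x$ outside $U$.

**Lemma 6.** *If the defect is at most $\kappa$ at each $r\in U$, then $h=\nu/P_\theta$ satisfies $\mathbb E_\theta[\mathrm{osc}_Uh]\le|U|\gamma^{-|U|-1}\kappa$.*

*Proof.* The summand in the defect equals $P_\theta(x)P_\theta(-x_r\mid x_{\setminus r})|h(x)-h(x^r)|$. Hence $\mathbb E_\theta|h(X)-h(X^r)|\le\kappa/\gamma$. The oscillation is at most the sum of these increments over all edges of the subcube indexed by $U$. Each vertex of that subcube has conditional probability at least $\gamma^{|U|}$. ∎

*Proof of Proposition 3.* Give the true and candidate components disjoint indices. Put $\nu_a=w_aP_a$ for true components and $\nu_b=P\pi_b$ for candidate components. Both families sum to $P$.

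Each true $\nu_a$ has defect zero with respect to $P_a$. For the candidates, let $P'(x)=P(x_{\setminus r})Q(x_r\mid x_{\setminus r})$, so that $\|P-P'\|_1\le\kappa$. For fixed $x_{\setminus r}$, the measure $P'\pi_b$ is proportional to $e^{H_b}$ and so has defect zero at $r$. Thus $\nu_b$ has defect at most $2\kappa$ with respect to $P_b$, at every node.

Apply Lemma 5 to all these models, with unit weights, the empty pinning, $\eta=\varepsilon'$, and an exponent $D'$ chosen below. Let $\tau=\sigma^{D'}$, and let $A$ be the anchor set of the representatives. For a configuration $x$ outside $S\cup A$, define $\nu^z(x)=\sum_y\nu(z,y,x)$, where $y$ ranges over configurations on $A$. Lemma 6 with $U=A$ shows that, for every index $i$,
$$\sum_{y,x}\big|\nu_i(z,y,x)-\nu_i^z(x)\Psi_{\bar i}(y\mid x)\big|\le C(\kappa+\tau).$$

Fix a candidate component, labeled $0$. Multiply the identity $\sum_b\nu_b=\sum_a\nu_a$, restricted to $x_S=z$, by the function $g_{\bar0}$ from (5), and sum over $y$. This gives
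$$\Big\|\sum_{\text{candidate }b:\ \bar b=\bar0}\nu_b^z-\sum_{\text{true }a:\ \bar a=\bar0}\nu_a^z\Big\|_1\le\sigma^{-C}(\kappa+\tau).\tag{7}$$

On the slice $x_S=z$, every model in (7) is proportional to $P_0$ up to a factor $e^{\pm2\tau}$. Also, $\nu_b/\nu_0=e^{t_b-t_0+H_b-H_0}$ exactly. Hence the first sum in (7) is $\xi(x)\nu_0^z(x)$ and the second is $\xi'(x)P_0^z(x)$. Here $\xi\ge1$ and $\xi'\ge0$, and each is constant up to a factor $e^{\pm2\tau}$. Dividing by $\xi$, and using that $\nu_0$ has mass at most one, we obtain a constant $t\ge0$ with
$$\|\nu_0^z-tP_0^z\|_1\le\sigma^{-C}(\kappa+\tau).$$

It remains to remove the pinning. Let $h=\nu_0/P_0$. The ratio $\nu_0^z(x)/P_0^z(x)$ is an average of values of $h$ on the subcube indexed by $S\cup A$. The marginal probability of $x$ under $P_0$ is at most $\gamma^{-|S|}P_0^z(x)$. By Lemma 6,
$$\|\nu_0-tP_0\|_1\le\mathbb E_{P_0}[\mathrm{osc}_{S\cup A}h]+\gamma^{-|S|}\|\nu_0^z-tP_0^z\|_1\le\sigma^{-C}(\kappa+\tau).$$
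Comparing total masses gives the same bound for $|t-\mathbb E_P\pi_0|$.

The constant $C$ does not depend on $D'$. Take an integer $D'\ge C+2$ and set $C_3=D'(D'+4)^{6k}$. Then $\kappa\le\tau$, and the total error is at most $4\sigma^2\le\varepsilon'$. ∎

### 6.2 Proof of Theorem 1

Choose $\varepsilon'$ of order $c\varepsilon/p$, set $\eta=(\varepsilon')^{2C_3+4}$, and compute the list $\mathcal L$ of Proposition 2. Form all candidates with components in $\mathcal L$ and offsets
$$t_b\in\eta\mathbb Z\cap[-\lambda p+\log\eta-1,\ 0].$$
There are $\eta^{-C}$ candidates.

One of them is close to $P$. To construct it, omit the components of weight less than $\eta$ and replace the others by their approximations in $\mathcal L$. For each approximation, with partition function $Z_b$, round $\log(2^pw_b/Z_b)$ down to the grid. This is possible because $1\le2^{-p}Z_b\le e^{\lambda p}$. The resulting candidate $Q^*$ satisfies $\|P-Q^*\|_1\le Cp^2\eta$.

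On fresh samples, choose the candidate $\widehat Q$ that minimizes the empirical version of
$$R(Q)=\sum_r\mathbb E_P[-\log Q(X_r\mid X_{\setminus r})].$$
The difference $R(Q)-R(P)$ is a sum of expected Kullback–Leibler divergences between binary laws with probabilities at least $\gamma$. Therefore
$$\tfrac12\sum_r\mathbb E_P(\mu_r^P-\mu_r^Q)^2\le R(Q)-R(P)\le C\sum_r\mathbb E_P|\mu_r^P-\mu_r^Q|\le Cp\|P-Q\|_1 .$$
The loss is at most $Cp$, so $\eta^{-C}\log(1/\delta)$ samples estimate every $R(Q)$ to within $\eta$. Comparison with $Q^*$ gives
$$\max_r\mathbb E_P|\mu_r^P-\mu_r^{\widehat Q}|\le C\sqrt{p^3\eta}\le(\varepsilon')^{C_3}.$$

By Proposition 3, $P=\sum_bP\pi_b$ is within $k\varepsilon'$ of $\sum_b\mathbb E_P[\pi_b]P_b$. Let $\widehat w_b$ be the empirical mean of $\pi_b$ on a further batch, and output $\widehat P=\sum_b\widehat w_bP_b$. Allocating failure probability $\delta/3$ to each of the three stages, we have $\|\widehat P-P\|_1\le\varepsilon$ with probability at least $1-\delta$.

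All accuracies are at least $(\varepsilon/p)^C$, which gives the sample bound. The two running times follow from the two dictionary sizes in Lemma 3. ∎

## 7 Conclusion

Local conditional regression can learn a mixture of Ising models under the same width condition that suffices for a single model, with polynomially many samples and no partition function. The only superpolynomial step is the search through the dictionary for a violated calibration test. A known envelope makes that search polynomial. Whether polynomial time is possible under A1 alone remains open. It would also be useful to obtain explicit exponents in Lemmas 1 and 2.

## A Proofs for Section 4.1

### A.1 Two exact independence statements

For a homogeneous multilinear quadratic form $\Gamma$, let $\mathrm{mat}(\Gamma)$ be the largest number of disjoint pairs with nonzero coefficients. A function on a cube has *type* $(\Gamma,m)$ if it equals $e^\Gamma\sum_{i\le m}c_ie^{\ell_i}$ for real numbers $c_i$ and linear forms $\ell_i$.

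**Lemma 7.** *For all $K,m$ there is a number $M_0(K,m)$ with the following property. Suppose that $E_b$ has type $(\Gamma_b,m)$ for $0\le b\le K$, that $\mathrm{mat}(\Gamma_b-\Gamma_0)\ge M_0$ for $b\ge1$, and that $\sum_bE_b=0$. Then $E_0=0$.*

*Proof.* We first show that
$$e^\Gamma\text{ has type }(0,m)\quad\Longrightarrow\quad\mathrm{mat}(\Gamma)<2m.\tag{8}$$
Take a matching of size $s\ge1$. Let $u,v\in\{-1,1\}^s$ be the spins at its left and right ends, and fix the other spins. As a matrix indexed by $(u,v)$, the function $e^\Gamma$ has rank at most $m$. After rescaling rows and columns, so does $e^{u^\top Jv}$, where $J$ has nonzero diagonal entries.

Put $\phi_i(v)=e^{2(Jv)_i}$. For $I\subseteq\{1,\dots,s\}$, let $U_I$ be the span of the products $\prod_{i\in I'}\phi_i$ over $I'\subseteq I$. The rank bound gives $\dim U_I\le m$.

Starting from $I=\emptyset$, add indices as long as some index increases the dimension. We end with $|I|\le m-1$ and $\phi_iU_I\subseteq U_I$ for all $i\notin I$. Since $1\in U_I$, the space contains every polynomial in these $\phi_i$. Thus the vector $((Jv)_i)_{i\notin I}$ takes at most $m$ values.

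On the other hand, a generic combination of the rows of $J$ outside $I$ has at least $s-|I|$ nonzero coefficients. Such a linear form takes at least $s-|I|+1$ values on the cube. Hence $s-m+2\le m$, which proves (8).

Now suppose that $E_0\ne0$. Choose one term $e^{\Gamma_K+\ell}$ of $E_K$, and define
$$\partial_jE=\big(Ee^{-\Gamma_K-\ell}\big)\big|_{y_j=1}-\big(Ee^{-\Gamma_K-\ell}\big)\big|_{y_j=-1}.$$
If $\partial_jE_0=0$ for all $j$, then $E_0$ is a nonzero multiple of $e^{\Gamma_K+\ell}$. In that case $e^{\Gamma_K-\Gamma_0}$ has type $(0,m)$, which contradicts (8) when $\mathrm{mat}(\Gamma_K-\Gamma_0)\ge2m$. So we may choose $j$ with $\partial_jE_0\ne0$, and apply $\partial_j$ to the whole identity.

This operation removes one term from $E_K$ and does not split its other terms, because they share the quadratic part $\Gamma_K$. It at most doubles the number of terms in each other $E_b$. It lowers each $\mathrm{mat}(\Gamma_b-\Gamma_0)$ by at most one.

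Repeat until $E_K,\dots,E_1$ have all been removed. This takes at most $R=R(K,m)$ steps, where $R(0,m)=0$ and $R(K,m)=m+R(K-1,2^mm)$. With $M_0=R+2^{R+1}m$, every step is justified. At the end, the identity says that a nonzero function vanishes, a contradiction. ∎

We fix $M=\max\{M_0(2k,2k),8k\}$. The next lemma is a version of the identifiability of product mixtures (compare Allman et al., 2009).

**Lemma 8.** *Let $\Lambda,\Lambda'$ be possibly empty sets of at most $2k$ linear forms. Suppose that within each set, any two forms differ in at least $M$ coefficients. If $\sum_{\ell\in\Lambda}c_\ell e^\ell=\sum_{\ell\in\Lambda'}c'_\ell e^\ell$ with all coefficients nonzero, then $\Lambda=\Lambda'$.*

*Proof.* Suppose that $\ell_0\in\Lambda\setminus\Lambda'$. At most one form in $\Lambda'$ differs from $\ell_0$ in fewer than $M/2$ coefficients. Treating that form first, choose distinct nodes $j(\ell)$, one for each $\ell\in(\Lambda\cup\Lambda')\setminus\{\ell_0\}$, at which $\ell$ differs from $\ell_0$.

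At $j=j(\ell)$, apply the operator $E\mapsto e^{-\ell_j}E|_{y_j=1}-e^{\ell_j}E|_{y_j=-1}$. It deletes coordinate $j$ from any $e^{\ell'}$ and multiplies the result by $2\sinh(\ell'_j-\ell_j)$. Together, these operators annihilate every term except $e^{\ell_0}$, a contradiction. The reverse inclusion is symmetric. ∎

### A.2 Proofs of Lemmas 1 and 2

We use the Łojasiewicz inequality (Bochnak et al., 1998, Corollary 2.6.7). If $f,g$ are continuous semialgebraic functions on a compact semialgebraic set, and $g=0$ implies $f=0$, then $|f|^N\le C|g|$ for some $N$ and $C$.

Up to relabeling there are finitely many patterns, so fix one. Use the exponentials of the parameters as coordinates, subject to the equalities of couplings that the pattern requires. The domain is compact and semialgebraic, and the entries of $e^{H_\theta}$ are Laurent monomials in these coordinates.

Let $s$ be the smallest difference of exponentiated parameters over all witnesses, with $s=1$ if there are none. It is continuous and semialgebraic, and $s\ge c\sigma$ for $\sigma$-separated families.

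*Lemma 1.* Suppose that $s>0$ and $\sum_a\beta_ae^{H_{\theta^a}}=0$. By Lemma 7, the sum over each class vanishes. Dividing by the common quadratic factor and applying Lemma 8 with $\Lambda'=\emptyset$ gives $\beta=0$. Thus $\det(F^\top F)=0$ implies $s=0$, and the Łojasiewicz inequality gives the determinant bound. The singular value bounds follow because the dimensions are bounded and the entries lie between positive constants. ∎

*Lemma 2.* Define $s$ using both families. Suppose that $\Delta=0$, $s>0$ and $\tilde\beta_a\ne0$, and let $\mathcal C$ be the class of $a$. Set $J=(\theta^a_{jr})_{j\in A}$ and $\tilde J=(\tilde\theta^a_{jr})_{j\in A}$. These vectors are shared by all members of $\mathcal C$ in their respective families.

Fix $y_r=\xi\in\{-1,1\}$. The two families have the same couplings inside $A$, so Lemma 7 shows that their sums over $\mathcal C$ agree. Lemma 8 then gives equality of the nonempty sets
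$$\{(\theta^b_j)_{j\in A}+\xi J:\ b\in\mathcal C,\ \beta_b\ne0\}=\{(\tilde\theta^b_j)_{j\in A}+\xi\tilde J:\ b\in\mathcal C,\ \tilde\beta_b\ne0\}.$$
Average each set, and subtract the equation for $\xi=-1$ from the equation for $\xi=1$. This yields $J=\tilde J$.

Hence $\Delta=0$ implies $s\,|\tilde\beta_a|\,|e^{\theta^a_{jr}}-e^{\tilde\theta^a_{jr}}|=0$. Differences of parameters are comparable to differences of their exponentials, so we may use the latter in $\Delta$. The Łojasiewicz inequality completes the proof. ∎

### A.3 Proof of Lemma 3

Every $\omega\in\Omega_B$ has $\|\omega\|_1\le C$. The Taylor polynomial $\sum_{i\le d}(\omega\cdot x)^i/i!$ has uniform error at most $e^CC^{d+1}/(d+1)!$, and its coefficients in the basis $\chi_T$ have $\ell_1$-norm at most $e^C$. So we may take all sets of size at most $d=C\log(1/\alpha)/\log\log(1/\alpha)$.

Under A2, put $q_l=2k^2\sum_{j\in B}q_{jl}$. Then $|\omega_l|\le q_l$ and $\sum_lq_l\le C\log p$. We have
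$$e^{\omega\cdot x}=\sum_Tc_T\chi_T(x),\qquad c_T=\prod_l\cosh\omega_l\prod_{l\in T}\tanh\omega_l .$$
Draw $T$ by including each $l$ independently with probability $q_l/(1+q_l)$. Then $c_T\chi_T(x)/\mathbb P(T)$ is an unbiased estimate of $e^{\omega\cdot x}$, and its absolute value is at most $e^{\|\omega\|_1}\prod_l(1+q_l)\le p^C$.

Average $p^C\alpha^{-2}\log(1/\delta')$ independent draws, as in Maurey's empirical method. Hoeffding's inequality, with a union bound over the at most $2^p$ points and the constantly many vectors $\omega$, gives the claim. ∎

### A.4 Proof of Lemma 4

Each coordinate of the gradient of (1) is the expectation of a function bounded by $2$, so the oracle gives it to within $2\kappa$. The feasible set has $\ell_1$-diameter $2(\lambda+1)$. After $T$ steps, averaged projected gradient descent therefore has excess loss at most $C(\sqrt{p/T}+\kappa)$, which is $C\kappa$ for $T=\lceil p/\kappa^2\rceil$.

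Let $e$ be the parameter error. The gradient vanishes at the true parameter, and $\log\cosh$ is strongly convex on $[-\lambda-1,\lambda+1]$. Hence $\mathbb E(e\cdot\tilde X)^2\le C\kappa$. The conditional variance of each $X_l$ given the other spins is at least $4\gamma(1-\gamma)$, so $e_l^2\le C\kappa$ for every coupling. The error in the field is then at most $Cp\sqrt\kappa$ by the triangle inequality. ∎
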